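\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diverge}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[The inviscid limit of viscous traveling waves]{The inviscid limit of traveling wave solutions to the free boundary incompressible Navier-Stokes equations: the radiation condition and wave resistance}
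\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the steady waves raised by a localized pressure disturbance moving over a two-dimensional layer of viscous incompressible fluid with a no-slip bottom and a free upper surface. At every speed other than the critical one, we solve the free boundary Navier-Stokes equations for all small viscosities $\nu$, under a smallness condition on the disturbance that is independent of $\nu$. As $\nu\to0$ the solutions converge to the unique small irrotational solution of the nonlinear Euler equations that is undisturbed far ahead of the source. This derives the radiation condition of ship wave theory from the Navier-Stokes equations. The total rate of dissipation converges to the inviscid wave resistance, which is typically positive below the critical speed, and in the limit all of this energy is lost at distances of order $\nu^{-1/2}$ behind the source. The solutions do not stay bounded in Sobolev spaces, and we construct them by degree theory from uniform pointwise bounds.
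\end{abstract}

\maketitle

\section{Introduction}

Two mathematical theories describe the waves raised by a disturbance that moves steadily over a layer of fluid. The classical one is inviscid and underlies the theory of ship waves. The recent one, begun by Leoni and Tice \cite{LT} and extended to inclined and periodic layers by Koganemaru and Tice \cite{KT}, is based on the free boundary Navier-Stokes equations (see Section \ref{s:prev}). For slow disturbances the two look very different. The viscous waves decay in both directions. The inviscid waves do not decay, and the equations do not determine them unless one postulates that the fluid far ahead of the source is undisturbed. In this paper we prove that, in two dimensions, the viscous waves exist uniformly down to zero viscosity and converge to the inviscid waves selected by this postulate. We also identify the limit of the energy that they dissipate.

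\subsection{Description of the fluid in the traveling frame}

Consider a fluid of density $\rho$ and viscosity $\mu$ over a flat horizontal bottom, with depth $b$ at rest, under gravity $\mathfrak g$ and without surface tension. A pressure disturbance moves along its surface with speed $\gamma>0$. We work in the frame of the disturbance, oriented so that the fluid streams to the right, and measure length, velocity and pressure in units of $b$, $\gamma$ and $\rho\gamma^2$. Two parameters remain:
\[
g=\mathfrak g b/\gamma^2,\qquad \nu=\mu/(\rho\gamma b).
\]
The speed is \emph{subcritical} if $g>1$ and \emph{supercritical} if $g<1$. The fluid occupies the set $\{0<y<1+\eta(x)\}$. Its velocity $v$ and the excess $p$ of its pressure over the hydrostatic value satisfy
\begin{equation}\label{NS}
\begin{cases}
v\cdot\nabla v+\nabla p-\nu\Delta v=0,\quad \diverge v=0&\text{for }0<y<1+\eta,\\
v\cdot\cN=0,\quad S\cN=(g\eta+\varphi)\cN&\text{for }y=1+\eta,\\
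v=e_1&\text{for }y=0,\\
\int_0^{1+\eta}v_1\,dy=1.
\end{cases}
\end{equation}
Here $S=pI-\nu\bD v$, $\bD v=\nabla v+(\nabla v)^T$, $\cN=(-\eta',1)$, and $\varphi=\varphi(x)$ is the applied pressure. This is the traveling wave system of \cite{LT,KT} in dimension two, with no incline or surface tension and with applied stress $\varphi I$. The last equation is automatic when $(v,\eta)\to(e_1,0)$ at infinity.

\subsection{The inviscid problem and the radiation condition}

The irrotational counterpart of \eqref{NS} is
\begin{equation}\label{Euler}
\begin{cases}
\diverge v=\operatorname{curl}v=0&\text{for }0<y<1+\eta,\\
v\cdot\cN=0,\quad \tfrac12(|v|^2-1)+g\eta+\varphi=0&\text{for }y=1+\eta,\\
v_2=0&\text{for }y=0,\\
\int_0^{1+\eta}v_1\,dy=1,
\end{cases}
\end{equation}
with pressure $p=\frac12(1-|v|^2)$. Its linearization is $\sm(k)\hat\eta(k)=\hat\varphi(k)$, where
\[
\sm(k)=k\coth k-g,\qquad \hat\varphi(k)=\int_\R e^{-ikx}\varphi(x)\,dx .
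\]
For $g>1$ the symbol $\sm$ has a unique positive zero $k_0$. The linear problem then has a two-parameter family of bounded solutions, none of which decays at both ends unless $\hat\varphi(k_0)=0$. Since \eqref{Euler} is invariant under reversal of the flow, nothing in it places the waves behind the source rather than ahead of it. One therefore imposes the \emph{radiation condition} that $(v,\eta)\to(e_1,0)$ as $x\to-\infty$. The horizontal force on the source, $-\int\varphi\eta'\,dx$, is then called the \emph{wave resistance}.

\subsection{Previous work}\label{s:prev}

The linear inviscid theory goes back to Rayleigh \cite{Ra} and Kelvin \cite{Th}. Rayleigh selected a solution by adding an artificial friction and letting it vanish. This device and the linear formula for the resistance can be found in Lamb \cite{La}, and Stoker \cite{Sto} derives the condition from the linear initial value problem. Small solutions of the nonlinear problem \eqref{Euler} with a wave train downstream were constructed by Beale \cite{Be} and studied through spatial dynamics by Mielke \cite{Mi}. Wheeler \cite{Wh} constructed large pressure-driven waves at supercritical speeds. At the nonlinear level there is a further question, raised by Benjamin \cite{Bj}, of whether a source that makes waves also changes the mean level and current ahead of it.

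Viscous traveling waves were constructed in \cite{LT} by the implicit function theorem. That theory now covers several layers \cite{ST1}, inclined and periodic layers \cite{KT}, Navier slip \cite{KT2}, slow and stationary sources \cite{ST2}, and heat conduction \cite{CT}. Banihashemi and Nguyen \cite{BN} found large forced periodic waves. On an incline, Stevenson and Tice \cite{ST4} constructed gravity-driven bores, and Abraham and Wheeler \cite{AW} constructed global branches of roll waves. None of these works treats the limit in which \eqref{NS} becomes \eqref{Euler}. The closest result in this line is due to Stevenson and Tice \cite{ST3}, who let the viscosity vanish for traveling waves of a damped shallow water system; there the damping remains in the limit.

For the time-dependent free surface problem in infinite depth, Masmoudi and Rousset \cite{MR} proved the inviscid limit on a short time interval. For steady flow over a moving plate in a fixed domain, Guo and Nguyen \cite{GN} justified the Prandtl expansion on a short interval along the plate. To our knowledge, neither the radiation condition nor the wave resistance has previously been derived from the nonlinear Navier-Stokes equations.

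\subsection{Reformulation in a fixed domain}

Let $z$ be the stream function, so that $\nabla z=(-v_2,v_1)$, with $z=0$ on the bottom and $z=1$ on the surface. When $v_1>0$ the streamlines are graphs $y=z+\xi(x,z)$, and we use $(x,z)$ as coordinates, following von Mises (see \cite{OS}) and Dubreil-Jacotin \cite{DJ}. The fluid domain becomes $\Omega=\Sigma\times(0,1)$, where $\Sigma=\R$, or $\Sigma=L\T=\R/L\mathbb Z$ for periodic flows. We write $D=(\p_x,\p_z)$. The function $\xi$ vanishes at $z=0$ and determines the flow through
\begin{equation}\label{vxi}
\eta=\xi(\cdot,1),\qquad J=1+\xi_z,\qquad v=(1,\xi_x)/J .
\end{equation}
These formulas build in the divergence, kinematic and flux conditions. The no-slip condition becomes $\xi_z(\cdot,0)=0$. Let $H^\infty=\bigcap_jH^j$.

\begin{defn}
Let $\xi$ vanish at $z=0$ and satisfy $\norm{D\xi}_\infty\le1/4$. We call $\xi$ a \emph{viscous wave} if $\xi\in H^\infty(\Omega)$ and \eqref{vxi} solves \eqref{NS} with some $p\in H^\infty(\Omega)$. Its size is
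\[
[\xi]_\nu=\norm{D\xi}_\infty+\sqrt\nu\,\norm{D^2\xi}_\infty .
\]
We call $\xi$ an \emph{irrotational wave} if $\Sigma=\R$, $\xi\in C^\infty(\overline\Omega)$, and \eqref{vxi} solves \eqref{Euler}. It \emph{satisfies the radiation condition} if $\norm{D\xi}_{L^2(Q_x)}\to0$ as $x\to-\infty$, where $Q_x=(x,x+1)\times(0,1)$.
\end{defn}

The weight $\sqrt\nu$ leaves room for a boundary layer. For a viscous wave and $I\subseteq\Sigma$, the rate of dissipation over $I$ is
\[
\fD(I)=\frac\nu2\int_I\int_0^{1+\eta}|\bD v|^2\,dy\,dx .
\]

\subsection{Statement of main results}

Fix $g\in(0,\infty)\setminus\{1\}$ and $r\ge1$. Throughout the paper,
\[
\varphi\in C_c^\infty((-r,r)),\qquad \ep=\norm{\varphi}_{H^4(\R)} ,
\]
and $\varphi$ is extended periodically when $\Sigma=L\T$. The first theorem gives solutions for a set of data that does not shrink with the viscosity.

\begin{thm}[Proved in Section \ref{s:exist}]\label{T1}
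There are positive constants $a_0,\ep_0,\nu_0,K$, depending only on $g$ and $r$, with the following property. Let $\ep\le\ep_0$ and $0<\nu\le\nu_0$, and let $\Sigma=\R$ or $\Sigma=L\T$ with $L\ge1/\nu$.
\begin{enumerate}
\item There exists a viscous wave with $[\xi]_\nu\le a_0$.
\item Every such wave satisfies $[\xi]_\nu+\norm{\eta}_{C^3_b}+\norm{v-e_1}_\infty+\norm{p}_\infty\le K\ep$.
\end{enumerate}
\end{thm}

In the next two theorems $\Sigma=\R$, the pressure $\varphi$ is fixed, and $\xi^\nu$ is any family of viscous waves with $[\xi^\nu]_\nu\le a_0$.

\begin{thm}[Proved in Section \ref{s:final}]\label{T2}
There is $a_1=a_1(g,r)>0$ such that the following hold after $\ep_0$ is decreased.
\begin{enumerate}
\item There is exactly one irrotational wave $\xi^0$ with $\norm{D\xi^0}_\infty\le a_1$ that satisfies the radiation condition.
\item As $\nu\to0$ we have $\eta^\nu\to\eta^0$ in $C^3_\loc(\R)$, $p^\nu\to p^0$ locally uniformly on $\overline\Omega$, and $v^\nu\to v^0$ in $L^q_\loc(\overline\Omega)$ for every $q<\infty$.
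\end{enumerate}
\end{thm}

\begin{thm}[Proved in Section \ref{s:final}]\label{T3}
In the setting of Theorem \ref{T2}, let $\cR=-\int_\R\varphi\,(\eta^0)'\,dx$ be the wave resistance of $\xi^0$.
\begin{enumerate}
\item The total dissipation satisfies $\fD^\nu(\R)\to\cR$ as $\nu\to0$.
\item If $g<1$, then $\cR=0$. If $g>1$, then
\begin{equation}\label{drag}
\Big|\cR-\frac{k_0|\hat\varphi(k_0)|^2}{\sm'(k_0)}\Big|\le C(g,r)\,\ep^3,\qquad \sm'(k_0)>0 .
\end{equation}
\item If $\sqrt\nu\,\ell^-_\nu\to0$ and $\sqrt\nu\,\ell^+_\nu\to\infty$, then $\fD^\nu(\R\setminus[\ell^-_\nu,\ell^+_\nu])\to0$.
\end{enumerate}
\end{thm}

We add three comments. First, if $g>1$ and $\varphi$ is a small multiple of a profile whose transform does not vanish at $k_0$, then $\cR>0$. The drag and the dissipation of these steady Navier-Stokes flows thus have a positive limit. By the third item, this happens because energy is carried far downstream before it is lost.

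Second, when $\cR>0$ the limit does not decay downstream: the proof shows that $\int_0^1|D\xi^0(x,z)|^2\,dz\ge c\cR$ for all $x>r$. Hence $\norm{v^\nu-e_1}_{L^2}\to\infty$, and the solutions leave every bounded set of the spaces used in \cite{LT,KT}.

Third, we do not prove that the viscous wave is unique for fixed $\nu$. The limit theorems hold for every choice. We also obtain no rate of convergence, and we do not treat surface tension, inclined layers or three dimensions.

\subsection{Discussion of techniques and plan of the proof}

For $g>1$ the inverse of the linearized operator is unbounded as $\nu\to0$. Moreover, the wave train keeps an amplitude of order $\ep$ over a length that tends to infinity, so that nonlinear corrections to its phase accumulate without bound. We therefore avoid linearizing the global problem. We prove an a priori bound for all small solutions and apply degree theory.

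The bound has three ingredients. At high frequencies the viscous problem is coercive uniformly in $\nu$, which controls derivatives along streamlines. Maximum principles for the vorticity and the Bernoulli function then control the boundary layer by quantities that are locally compact. The use of the Bernoulli function is inspired by Gilbarg and Weinberger \cite{GW} and by Prandtl theory in von Mises variables \cite{OS}. Finally, the resonant frequency is controlled by an exact energy flux $\cE(x)$, which is monotone away from the source and positive on free inviscid waves. This is a nonlinear form of Rellich's flux argument \cite{Re}. The relation between such a flux and wave resistance is classical \cite{La,BL}.

The sign of $\cE$ also yields the radiation condition, once we know that the limit is irrotational and has the correct Bernoulli constant. This is not automatic. Waves in a viscous fluid drive a mean flow at second order \cite{LH}, and in a subcritical stream a mean flow can extend upstream. We exclude it by means of the no-slip condition. In a layer of thickness $\sqrt\nu$, as in Kato's criterion \cite{Ka}, any nonparallel limit flow dissipates energy at a rate of at least order $\sqrt\nu$ per unit length. The waves therefore die out over a distance much shorter than the length $1/\nu$ on which the mean flow can change. The mean flow is then the same on both sides of the wave train, and the opposite signs of $\cE$ on the two sides force it to vanish.

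\subsection{Notation and outline}

We regard $v$ and $p$ as functions of $(x,z)$, but $\nabla=(\p_1,\p_2)$, $\diverge$, $\Delta$ and $\bD$ always refer to the physical variables $(x,y)$. We set $u=v-e_1$ and $\cN=(-\xi_x,1)$ in all of $\Omega$. Periodic functions are also viewed as functions on $\R\times(0,1)$. The norm of $H^s(\R;L^2(0,1))$ is $\norm{\cdot}_s$, and for integers $j$ we put
\[
|f|_j=\sup_{x}\sum_{i\le j}\norm{\p_x^if}_{L^2(Q_x)} .
\]
We let $\cV=\{\psi\in H^2(\Omega):\psi=\psi_z=0\text{ at }z=0\}$. Constants, including those implicit in $\lesssim$ and in the word ``small'', depend only on $g$ and $r$ unless indicated otherwise. We always assume $\nu\le1/(4r)$.

Section \ref{s:struct} collects the identities satisfied by a wave, and Section \ref{s:lin} contains the linear analysis. Section \ref{s:nonlin} proves the uniform bound and Theorem \ref{T1}. Section \ref{s:limit} treats the inviscid limit. The standard tools that we quote are stated in the appendix.

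\section{Structure of the flattened system}\label{s:struct}

The chain rule gives $dy=J\,dz$, $\nabla z=\cN/J$, and
\begin{equation}\label{chain}
\p_1=\p_x-\frac{\xi_x}{J}\p_z,\quad \p_2=\frac1J\p_z,\quad v\cdot\nabla=\frac1J\p_x,\quad J\diverge X=\p_x(JX_1)+\p_z(X\cdot\cN).
\end{equation}
We will use the map
\[
\sA(W)=\Big(\frac{W_1}{1+W_2},\ \frac12-\frac{1+W_1^2}{2(1+W_2)^2}\Big)=W+O(|W|^2),
\]
whose Jacobian matrix is symmetric. With $q=\frac12(|v|^2-1)$ we have $\sA(D\xi)=(v_2,-q)$. The vorticity $\omega=\p_1v_2-\p_2v_1$ is, by \eqref{chain},
\begin{equation}\label{vort}
\omega=D\cdot\sA(D\xi),\qquad\text{and so}\qquad |D^2\xi|\lesssim|\omega|+|D\xi_x| .
\end{equation}
In particular, \eqref{Euler} is equivalent to
\begin{equation}\label{Eflat}
D\cdot\sA(D\xi)=0\ \text{ in }\Omega,\qquad \xi=0\ \text{ at }z=0,\qquad \sA_2(D\xi)=g\eta+\varphi\ \text{ at }z=1 .
\end{equation}

\subsection{Momentum and energy}

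\begin{lem}
A viscous wave satisfies
\begin{equation}\label{mom}
\p_x(v+JSe_1)+\p_z(S\cN)=0 .
\end{equation}
The function $\Pi=(S\cN)_2$ satisfies
\begin{equation}\label{Pi}
\Pi=g\eta+\varphi+\p_x\int_z^1\big(v_2-\nu J(\bD v)_{12}\big)\,dz',\qquad p=\Pi+\nu(\bD v\,\cN)_2 .
\end{equation}
The energy flux
\begin{equation}\label{flux}
\cE(x)=\frac g2\eta^2+\int_0^1\Big(\frac12|u|^2-p\,\xi_z-\nu Ju\cdot\bD v\,e_1\Big)dz
\end{equation}
satisfies
\begin{equation}\label{dflux}
\cE'=-\varphi\eta'-\frac\nu2\int_0^1J|\bD v|^2\,dz .
\end{equation}
An irrotational wave satisfies the same identities with $\nu=0$.
\end{lem}

\begin{proof}
Multiplying $v\cdot\nabla v+\diverge S=0$ by $J$ gives \eqref{mom}. Integrating its second component down from the surface gives \eqref{Pi}. Its product with $u$ is
\[
\p_x\big(\tfrac12|u|^2+Ju\cdot Se_1\big)+\p_z(u\cdot S\cN)=-\tfrac\nu2J|\bD v|^2 .
\]
Here $Ju_1=-\xi_z$, and $u\cdot S\cN$ equals $0$ at $z=0$ and $(g\eta+\varphi)\eta'$ at $z=1$. Integration in $z$ gives \eqref{dflux}.
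\end{proof}

The tensor $\bD v$ differs by $O(|D\xi||D^2\xi|)$ from the symmetrized $D$-gradient of $(-\xi_z,\xi_x)$. Thus, for viscous waves with $\norm{D\xi}_\infty$ small, Korn's inequality \eqref{korn} gives
\begin{equation}\label{kornD}
\nu\norm{\xi}_{H^2(Q_x)}^2\lesssim\fD((x,x+1))\lesssim\nu\norm{D^2\xi}_{L^2(Q_x)}^2 .
\end{equation}
Integrating \eqref{dflux} over $\Sigma$, we obtain
\begin{equation}\label{total}
\fD(\Sigma)=-\int_\Sigma\varphi\eta'\,dx,\qquad \nu\norm{\xi}_{H^2(\Omega)}^2\lesssim\fD(\Sigma)\lesssim\ep\,[\xi]_\nu .
\end{equation}

\subsection{Vorticity and the Bernoulli function}

Let $B=p+q$ and $\cL=v\cdot\nabla-\nu\Delta$.

\begin{lem}
For a viscous wave the following hold.
\begin{enumerate}
\item For any smooth function $f=f(z)$,
\begin{equation}\label{Leq}
\cL\omega=0,\qquad \cL B=-\nu\omega^2,\qquad \cL q=-\frac{p_x}{J}-\nu|\nabla v|^2,\qquad \cL f=-\nu f''|v|^2+\nu f'\omega .
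\end{equation}
\item We have
\begin{equation}\label{Bz}
\nabla z\cdot\nabla B=-\omega|v|^2+\nu\omega_x/J .
\end{equation}
\item For any smooth $Y$ that vanishes at $z=0$,
\begin{equation}\label{BY}
\int_0^1B_xY\,dz=\nu\p_x\int_0^1\xi_x\omega Y\,dz+\nu\int_0^1J\omega\,(\nabla z\cdot\nabla Y-\omega Y)\,dz-\nu J|v|^2\omega Y\big|_{z=1}.
\end{equation}
\item With $\tau=v/|v|$ and $n=\cN/|\cN|$,
\begin{equation}\label{frame}
p=n\cdot Sn-\frac{2\nu\,\tau\cdot v_x}{|\cN|},\qquad \nu\omega=\tau\cdot Sn+\frac{2\nu\,n\cdot v_x}{|\cN|},\qquad \omega\big|_{z=1}=\frac{2\eta''}{J(1+\eta'^2)} .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The momentum equation can be written as $\nabla B+\omega\nabla z=\nu(-\p_2\omega,\p_1\omega)$, and we have $\Delta z=-\omega$ and $|\nabla z|=|v|$. Its product with $\nabla z$ is \eqref{Bz}. Its product with $v$ is
\begin{equation}\label{Bx}
v\cdot\nabla B=-\nu\nabla z\cdot\nabla\omega .
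\end{equation}
Its curl is $\cL\omega=0$. Its divergence is $\Delta B+\nabla z\cdot\nabla\omega=\omega^2$, which with \eqref{Bx} gives the formula for $\cL B$. The other two formulas in \eqref{Leq} are direct computations. For \eqref{BY}, multiply \eqref{Bx} by $JY$, integrate in $z$, and apply the last formula of \eqref{chain} to $X=\omega Y\nabla z$.

For the last item, note that $\p_\tau=|\cN|^{-1}\p_x$. In the frame $(\tau,n)$ we have $n\cdot\bD v\,n=-2\tau\cdot\p_\tau v$, because $\diverge v=0$, and $\tau\cdot\bD v\,n=2n\cdot\p_\tau v-\omega$. These give the first two formulas. The third follows since $\tau\cdot Sn=0$ at $z=1$.
\end{proof}

\subsection{The weak formulation}

Define the bilinear form
\[
\mathfrak b(\xi,\psi)=\int_\Omega D\xi_x\cdot D\psi+\nu\int_\Omega\big(4\xi_{xz}\psi_{xz}+(\xi_{zz}-\xi_{xx})(\psi_{zz}-\psi_{xx})\big)+g\int_{z=1}\xi\psi_x .
\]

\begin{lem}\label{l:weak}
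There are smooth tensor-valued functions $\mathsf F$ and $\mathsf G$, with $\mathsf G(0)=0$, such that a function $\xi\in H^\infty(\Omega)\cap\cV$ with $\norm{D\xi}_\infty\le1/4$ is a viscous wave if and only if
\begin{equation}\label{weak}
\mathfrak b(\xi,\psi)=\int_\Omega F\cdot D\psi+\nu\int_\Omega G:D^2\psi-\int_{z=1}\varphi\psi_x\qquad\text{for all }\psi\in\cV,
\end{equation}
where
\begin{equation}\label{FG}
F=\p_x\big(D\xi-\sA(D\xi)\big)+\nu\,\mathsf F(D\xi)(D^2\xi,D^2\xi),\qquad G=\mathsf G(D\xi)D^2\xi .
\end{equation}
\end{lem}

\begin{proof}
For $\psi\in\cV$ let $w=(\p_2\psi,-\p_1\psi)$. This field is divergence free and vanishes on the bottom. By \eqref{chain}, it satisfies $w\cdot\cN=-\psi_x$ and $v_x\cdot w=-\p_x\sA(D\xi)\cdot D\psi$. Testing \eqref{NS} with $w$ therefore gives
\[
\int_\Omega\p_x\sA(D\xi)\cdot D\psi-\frac\nu2\int_\Omega J\,\bD v:\bD w+\int_{z=1}(g\eta+\varphi)\psi_x=0 .
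\]
The tensor $\bD v$ is linear in $D^2\xi$, while $\bD w$ is the sum of a term linear in $D^2\psi$ and a term bilinear in $(D^2\xi,D\psi)$. All coefficients are smooth functions of $D\xi$. Separating the part that is linear in $\xi$ gives \eqref{weak}.

For the converse, work on $\R\times(0,1)$ with compactly supported $\psi$. Interior test functions show that $v\cdot\nabla v-\nu\Delta v=-\nabla p$ for some $p$. The identity then says that $S\cN-(g\eta+\varphi)\cN$ is orthogonal on $z=1$ to every $w$. Taking $\psi=0$ on $z=1$ shows that this vector equals $c(x)\cN$, and general $\psi$ shows that $c$ is constant. We subtract $c$ from $p$. Then \eqref{Pi} holds and shows that $p\in H^\infty(\Omega)$.
\end{proof}

\section{Linear analysis}\label{s:lin}

In this section $\Sigma=\R$.

\subsection{The viscous problem at high frequencies}

\begin{lem}\label{l:high}
Let $s\ge1$ and $\zeta\in H^\infty(\Omega)\cap\cV$. Suppose that $\mathfrak b(\zeta,\psi)=\int F\cdot D\psi+\nu\int G:D^2\psi+\int_{z=1}f\psi_x$ for all $\psi\in\cV$. Then, with a constant depending also on $s$,
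\[
\norm{D\zeta}_{s+1/2}+\sqrt\nu\norm{D^2\zeta}_s\lesssim\norm{F}_{s-1/2}+\sqrt\nu\norm{G}_s+\norm{f}_{H^s}+\norm{D\zeta}_0+\sqrt\nu\norm{D^2\zeta}_0 .
\]
\end{lem}

\begin{proof}
Take the Fourier transform in $x$. For fixed $k$, let $X$ and $Y$ be the $L^2(0,1)$ norms of the transforms of $D\zeta$ and $D^2\zeta$. Since $\hat\zeta(k,0)=0$, we have
\[
|\hat\zeta(k,1)|^2\le2\norm{\hat\zeta}_{L^2}\norm{\hat\zeta_z}_{L^2}\le X^2/|k| .
\]
Test the transformed equation with $\hat\zeta(k,\cdot)$. The imaginary part of the left side is $k(X^2-g|\hat\zeta(k,1)|^2)$. Its real part is at least $c\nu Y^2$, by \eqref{korn} applied to $e^{ikx}\hat\zeta(k,z)$. Thus for $|k|\ge1+2g$,
\[
|k|X^2+\nu Y^2\lesssim\norm{\hat F}_{L^2}X+\nu\norm{\hat G}_{L^2}Y+|\hat f|\,|k|^{1/2}X .
\]
Use Young's inequality, multiply by $|k|^{2s}$, and integrate. The remaining frequencies are controlled by the last two terms in the statement.
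\end{proof}

\subsection{The inviscid problem}

We consider functions $\zeta\in H^1_\loc(\overline\Omega)$ that vanish at $z=0$ and satisfy
\begin{equation}\label{linE}
\int_\Omega(D\zeta-f)\cdot D\psi=\int_{z=1}(g\zeta+\varphi)\psi
\end{equation}
for all compactly supported $\psi\in H^1(\Omega)$ that vanish at $z=0$. An irrotational wave solves \eqref{linE} with $f=D\xi-\sA(D\xi)$. The quadratic part of its flux is
\[
\cE_2[\zeta](x)=\frac g2\zeta(x,1)^2+\frac12\int_0^1(\zeta_x^2-\zeta_z^2)\,dz .
\]
Let $\mathsf T=-\p_z^2$ on $(0,1)$, with boundary conditions $\theta(0)=0$ and $\theta'(1)=g\theta(1)$. This operator is self-adjoint with compact resolvent. Zero is not an eigenvalue, since $g\ne1$. If $g<1$ there is no negative eigenvalue. If $g>1$ the only one is $-k_0^2$, with eigenfunction $\sinh(k_0z)$. Let $\lambda_+^2$ be the least positive eigenvalue, with $\lambda_+>0$.

\begin{lem}\label{l:liou}
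Let $\zeta$ solve \eqref{linE} with $f=0$ and $\varphi=0$, and suppose that $|D\zeta|_0<\infty$. If $g<1$, or if $\int_0^1\cE_2[\zeta]\,dx\le0$, then $\zeta=0$.
\end{lem}

\begin{proof}
The coefficient of $\zeta$ along an eigenfunction of $\mathsf T$ with eigenvalue $\lambda$ is a bounded solution of $c''=\lambda c$, so it vanishes when $\lambda>0$. Hence $\zeta=0$ if $g<1$, and $\zeta=c\sinh(k_0z)\cos(k_0x+\vartheta)$ if $g>1$. In the second case, the identity $g\sinh^2k_0=k_0^2\int_0^1(\cosh^2k_0z+\sinh^2k_0z)\,dz$ gives
\[
\cE_2[\zeta]\equiv\tfrac12c^2k_0^2\int_0^1\sinh^2(k_0z)\,dz .\qedhere
\]
\end{proof}

\begin{lem}\label{l:wt}
Let $0<\lambda<\lambda_+$ and $e^{-\lambda x}f\in L^2(\Omega)$. Then \eqref{linE} has a unique solution with $e^{-\lambda x}D\zeta\in L^2(\Omega)$, and
\[
\norm{e^{-\lambda x}D\zeta}_{L^2}\le C_\lambda\big(\norm{e^{-\lambda x}f}_{L^2}+\norm{e^{-\lambda x}\varphi}_{L^2}\big).
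\]
If $f=0$ and $g>1$, then $-\int\varphi\,\zeta_x(\cdot,1)\,dx=k_0|\hat\varphi(k_0)|^2/\sm'(k_0)$.
\end{lem}

\begin{proof}
Take the Fourier transform along the line $k\in\R-i\lambda$. The equation becomes the weak form of an equation for $(\mathsf T+k^2)\hat\zeta$. On this line $k^2$ is real only at $k=-i\lambda$, so $-k^2$ is never an eigenvalue of $\mathsf T$. For large $|k|$ the form is coercive in the norm $\norm{\theta'}_{L^2}+|k|\norm{\theta}_{L^2}$. The inverse is therefore uniformly bounded in the corresponding norms, and Plancherel's theorem gives the first assertion.

If $f=0$, then $\hat\zeta(k,1)=\hat\varphi(k)/\sm(k)$. Hence
\[
-\int_\R\varphi\,\zeta_x(\cdot,1)\,dx=-\frac{i}{2\pi}\int_{\R-i\lambda}\frac{k\,\hat\varphi(k)\hat\varphi(-k)}{\sm(k)}\,dk .
\]
The integrand is odd, so its integral over $\R+i\lambda$ is the negative of its integral over $\R-i\lambda$. Its only poles between the two lines are $\pm k_0$, each with residue $k_0|\hat\varphi(k_0)|^2/\sm'(k_0)$. The residue theorem gives the formula.
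\end{proof}

\section{Nonlinear analysis}\label{s:nonlin}

In Sections \ref{s:tang}--\ref{s:bound}, $\xi$ is a viscous wave on $\Sigma=\R$ or on $\Sigma=L\T$ with $L\ge1/\nu$. We write
\[
a=[\xi]_\nu,\qquad \delta=a+\ep,
\]
and we assume that $\delta$ and $\nu$ are small. We may assume that $\delta>0$.

\subsection{Estimates along streamlines}\label{s:tang}

\begin{prop}\label{p:tang}
We have $|D\xi|_4+\sqrt\nu\,|D^2\xi|_4\lesssim\delta$.
\end{prop}

\begin{proof}
Work on $\R\times(0,1)$. Let $\chi=\chi(x)$ range over the translates of a fixed function in $C_c^\infty(\R)$ that equals $1$ on $[0,1]$. Set
\[
M_s=\sup_\chi\big(\norm{\chi D\xi}_{s+1/2}+\sqrt\nu\norm{\chi D^2\xi}_s\big)<\infty .
\]
By a partition of unity, any other cutoff gives a quantity bounded by $CM_s$. Also $\norm{\chi\xi}_s\le\norm{\chi\xi_z}_s$.

We apply Lemma \ref{l:high} to $\chi\xi$. Expand by the Leibniz rule, and integrate by parts in $x$ in the single term $\int\chi'\xi_{xx}\psi$. This gives
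\[
\mathfrak b(\chi\xi,\psi)-\mathfrak b(\xi,\chi\psi)=\int(F_0\cdot D\psi+f_0\psi)+\nu\int G_0:D^2\psi-g\int_{z=1}\chi'\eta\,\psi .
\]
Here $F_0$ and $f_0$ are linear combinations of $\xi$, $D\xi$ and $\nu D^2\xi$, and $G_0$ is a linear combination of $\xi$ and $D\xi$. The coefficients are derivatives of $\chi$. Since $\psi(\cdot,0)=0$, we have
\begin{equation}\label{undiff}
\int_0^1f_0\psi\,dz=\int_0^1\Big(\int_z^1f_0\,dz'\Big)\psi_z\,dz,\qquad \psi(\cdot,1)=\int_0^1\psi_z\,dz .
\end{equation}
So all these terms have the form allowed in Lemma \ref{l:high}. With $s=4$, they contribute at most $CM_{7/2}$ to its right side.

Next, $\mathfrak b(\xi,\chi\psi)$ is given by \eqref{weak}. Apply \eqref{moser} in $x$ for each $z$ to the expressions \eqref{FG}, and use $\norm{D\xi}_\infty+\sqrt\nu\norm{D^2\xi}_\infty=a$. We find
\[
\norm{\chi F}_{7/2}+\sqrt\nu\norm{\chi G}_4\lesssim aM_4 ,
\]
and the same holds with derivatives of $\chi$ in place of $\chi$. The terms in which a derivative falls on $\chi$ rather than on $\psi$ are handled by \eqref{undiff}. The forcing contributes $C\ep$. Finally, commuting $\chi$ with $D$ and $D^2$ on the left side of the lemma costs $CM_{7/2}$. Altogether,
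\[
M_4\lesssim M_{7/2}+aM_4+a+\ep .
\]
By interpolation, $M_{7/2}\le\vartheta M_4+C_\vartheta a$ for every $\vartheta>0$. Taking $\vartheta$ and $a$ small gives $M_4\lesssim\delta$.
\end{proof}

\begin{cor}\label{c:pt}
The following hold.
\begin{enumerate}
\item The functions $\Pi$ and $\p_x^j\xi$, $j\le3$, are bounded by $C\delta$ in the H\"older space $C^{1/2}_b(\overline\Omega)$.
\item $\norm{\p_x^jD\xi}_\infty\lesssim\nu^{-1/4}\delta$ for $j\le3$.
\item $\norm{p-\Pi}_\infty\lesssim\sqrt\nu\,a$ and $|\Pi_z|_3\lesssim\delta$.
\item $\norm{p_x}_\infty+\nu\norm{\omega_x}_\infty\lesssim\delta$.
\end{enumerate}
\end{cor}

\begin{proof}
The claims about $\xi$ follow from Proposition \ref{p:tang} and \eqref{embed}. By \eqref{moser}, the functions $u$ and $\sqrt\nu\,\nabla v$ are bounded by $C\delta$ in the norm $\norm{\cdot}_\infty+|\cdot|_4$. Thus \eqref{Pi} gives $|\Pi|_3+|\Pi_z|_3\lesssim\delta$, the first and third items, and $\norm{p}_\infty+|p|_3\lesssim\delta$.

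It follows that $|S\cN|_3+|u+JSe_1|_3\lesssim\delta$. By \eqref{mom} we get $|\p_z(S\cN)|_2\lesssim\delta$, and so $\norm{S\cN}_\infty+\norm{\p_x(S\cN)}_\infty\lesssim\delta$. The second item gives $\nu(\norm{v_x}_\infty+\norm{v_{xx}}_\infty)\lesssim\sqrt\nu\,\delta$. The vectors $\tau$, $n$ and $\cN$ are smooth functions of $\xi_x$ alone. Differentiating the first two formulas of \eqref{frame} in $x$ now proves the last item.
\end{proof}

\subsection{Maximum principles}

The next proposition bounds the size of the wave, including its boundary layer, by three quantities that are equicontinuous.

\begin{prop}\label{p:max}
We have $a\lesssim\ep+\norm{\Pi}_\infty+\norm{\xi_x}_\infty+\norm{\eta''}_\infty$.
\end{prop}

\begin{proof}
The functions $q$, $\omega$ and $B$ are periodic or tend to zero as $|x|\to\infty$, so the positive maxima considered below are attained. We may assume that $|v|^2\ge3/4$.

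\emph{Step 1: the vorticity.} Let $0<\lambda\le1$ and $d=\lambda\sqrt\nu$. On $0\le z\le d$ put
\[
f(z)=M\Big(\frac{2z}d-\frac{z^2}{d^2}\Big),\qquad M=\norm{q}_\infty+\lambda^2\norm{\cL q}_\infty .
\]
Since $|\omega|\lesssim a/\sqrt\nu$, the last formula of \eqref{Leq} gives $\cL f\ge2M|v|^2/\lambda^2-CaM/\lambda\ge M/\lambda^2$. As $q=0$ at $z=0$, the maximum principle yields $|q|\le f$ in this layer. At $z=0$ we have $\omega=-q_z$, and hence $|\omega|\le2M/d$ there.

By \eqref{Leq} and Corollary \ref{c:pt}, $\norm{\cL q}_\infty\lesssim\delta$. By \eqref{frame}, $|\omega|\lesssim\delta$ at $z=1$. Since $\cL\omega=0$, we conclude that
\[
\sqrt\nu\norm{\omega}_\infty\lesssim\lambda^{-1}\norm{D\xi}_\infty+(\lambda+\sqrt\nu)\delta .
\]
By \eqref{vort} and the second item of Corollary \ref{c:pt}, $\sqrt\nu\norm{D^2\xi}_\infty\lesssim\sqrt\nu\norm{\omega}_\infty+\nu^{1/4}\delta$. Fixing $\lambda$ small, we obtain for small $\nu$ that
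\begin{equation}\label{step1}
a\lesssim\norm{D\xi}_\infty+\ep .
\end{equation}

\emph{Step 2: the Bernoulli function.} Now put
\[
f(z)=\norm{p}_\infty+M(3z-z^2),\qquad M=C_1\big(\norm{\eta''}_\infty+\sqrt\nu\,\delta+\delta^2\big),
\]
where $C_1$ is a large constant. Then $M\lesssim C_1\delta$ and $M\le f'\le3M$. We claim that $|B|\le f$. Otherwise, for one choice of sign, $Z=\pm B-f$ has a positive maximum. It is not attained at $z=0$, where $B=p$.

Suppose it is attained at $z=1$. Then $\nabla z\cdot\nabla Z\ge0$ there, and \eqref{Bz} gives $M|v|^2\le|\omega||v|^2+\nu|\omega_x|/J$. By the last formula of \eqref{frame} and Corollary \ref{c:pt}, the right side is at most $C(\norm{\eta''}_\infty+\sqrt\nu\,\delta)$. This is impossible for large $C_1$.

Suppose it is attained in the interior. Then $\nabla B=\pm f'\nabla z$ at that point, so \eqref{Bz} and the last item of Corollary \ref{c:pt} give $|\omega|\le3M+C\delta$ there. By \eqref{Leq},
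\[
0\le\nu^{-1}\cL Z=\mp\omega^2-2M|v|^2-f'\omega\le-M+C(M^2+\delta^2).
\]
This is impossible if $C_1$ is large and then $\delta$ is small. The claim follows.

Finally, $|D\xi|\lesssim|\sA(D\xi)|\lesssim|\xi_x|+|B|+|p|$. Combining this with the claim, \eqref{step1}, and the third item of Corollary \ref{c:pt}, we get
\[
a\lesssim\ep+\norm{\Pi}_\infty+\norm{\xi_x}_\infty+\norm{\eta''}_\infty+(\sqrt\nu+\delta)\delta .
\]
The last term can be absorbed.
\end{proof}

\subsection{The uniform bound}\label{s:bound}

Taking $Y=\theta(z)$ in \eqref{BY}, with $\theta\in C_c^\infty((0,1))$, gives
\begin{equation}\label{slow}
\frac{d}{dx}\int_0^1(B-\nu\xi_x\omega)\,\theta\,dz=\nu\int_0^1J\big(\omega|v|^2\theta'-\omega^2\theta\big)\,dz .
\end{equation}
So the moments of $B$ change only over lengths of order $1/\nu$. On such lengths the dissipation controls the whole flow.

\begin{lem}\label{l:slow}
For every $\theta\in C_c^\infty((0,1))$ and every $x$,
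\[
\Big|\int_0^1B(x,z)\theta(z)\,dz\Big|\le C_\theta\big(\sqrt{\ep a}+\ep+\sqrt\nu\,a\big),\qquad |\cE(x)|\lesssim\delta\sqrt{\ep a}.
\]
\end{lem}

\begin{proof}
Let $I$ be an interval of length $1/\nu$ containing $x$. By \eqref{total} and the Cauchy-Schwarz inequality,
\begin{equation}\label{avg}
\nu\int_I\big(\norm{D\xi(x',\cdot)}_{L^2}+\norm{\omega(x',\cdot)}_{L^2}\big)\,dx'\lesssim\sqrt{\ep a},\qquad \nu\int_I\int_0^1\omega^2\lesssim\ep a .
\end{equation}
By \eqref{slow}, the oscillation of $\int B\theta\,dz$ over $I$ is therefore at most $C_\theta(\sqrt{\ep a}+\sqrt\nu\,a)$. To bound its average over $I$, we use \eqref{Pi} to write
\[
B=q+g\eta+\varphi+\p_xH+O(\sqrt\nu\,a),\qquad \norm{H}_\infty\lesssim a .
\]
The terms $q$ and $g\eta$ contribute $C_\theta\sqrt{\ep a}$ by \eqref{avg}. The terms $\varphi$ and $\p_xH$ contribute $C_\theta\ep$ and $C_\theta\nu a$. This proves the first bound.

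By \eqref{dflux} and \eqref{total}, the oscillation of $\cE$ over $I$ is at most $C\ep a$. Since $|\cE(x')|\lesssim\delta\norm{D\xi(x',\cdot)}_{L^2}$, its average over $I$ is at most $C\delta\sqrt{\ep a}$ by \eqref{avg}.
\end{proof}

\begin{thm}\label{t:apriori}
There are positive $a_0,\nu_0,K_0$ such that every viscous wave with $\nu\le\nu_0$ and $[\xi]_\nu\le a_0$, on $\R$ or on $L\T$ with $L\ge1/\nu$, satisfies $[\xi]_\nu\le K_0\ep$.
\end{thm}

\begin{proof}
Otherwise there are waves $\xi_n$, of sizes $\alpha_n>0$, such that $\nu_n\to0$, $\alpha_n\to0$ and $\ep_n/\alpha_n\to0$. By Proposition \ref{p:max}, we can translate each of them in $x$ so that
\begin{equation}\label{nontriv}
\sup_{0\le z\le1}\big(|\Pi_n(0,z)|+|\p_x\xi_n(0,z)|\big)+|\eta_n''(0)|\ge c\,\alpha_n .
\end{equation}
By Corollary \ref{c:pt}, along a subsequence $\Pi_n/\alpha_n\to P$ and $\p_x^j\xi_n/\alpha_n\to\p_x^j\zeta$ for $j\le2$, locally uniformly. Also $D\xi_n/\alpha_n\to D\zeta$ weakly-$*$ in $L^\infty$.

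Since $B_n=\Pi_n-\p_z\xi_n+o(\alpha_n)$ uniformly, the first bound in Lemma \ref{l:slow} gives $P=\zeta_z$. Passing to the limit in \eqref{Pi} gives $P_z=-\zeta_{xx}$ and $P(\cdot,1)=g\zeta(\cdot,1)$. Thus $\zeta$ solves \eqref{linE} with zero data. Next, uniformly in $x$,
\[
\cE_n=\frac g2\eta_n^2+\int_0^1\Big(\frac12|D\xi_n|^2-\Pi_n\p_z\xi_n\Big)dz+o(\alpha_n^2).
\]
By Lemma \ref{l:slow}, $\cE_n=o(\alpha_n^2)$. Divide by $\alpha_n^2$, integrate over $0<x<1$, and use weak lower semicontinuity in the term $|D\xi_n|^2$. Since $P=\zeta_z$, the result is $\int_0^1\cE_2[\zeta]\,dx\le0$. Lemma \ref{l:liou} gives $\zeta=0$, and then $P=0$. This contradicts \eqref{nontriv}.
\end{proof}

\subsection{Solvability of the viscous problem}\label{s:exist}

\begin{proof}[Proof of Theorem \ref{T1}]
Decrease $a_0$ so that \eqref{total} and Lemma \ref{l:reg} apply, and choose $\ep_0$ with $K_0\ep_0<a_0$. After a further decrease of $\ep_0$ and $\nu_0$, the second item follows from Theorem \ref{t:apriori} and Corollary \ref{c:pt}. We turn to existence, with $\nu$ fixed.

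First let $\Sigma=L\T$. For $t\in[0,1]$ and $\xi\in H^4(\Omega)\cap\cV$ with $[\xi]_\nu\le a_0$, define $T_t(\xi)=\zeta\in\cV$ by
\begin{equation}\label{frozen}
\mathfrak b(\zeta,\psi)-\nu\int_\Omega\big(\mathsf G(D\xi)D^2\zeta\big):D^2\psi=\int_\Omega F\cdot D\psi-t\int_{z=1}\varphi\psi_x\qquad\text{for all }\psi\in\cV,
\end{equation}
where $F$ is computed from $\xi$ by \eqref{FG}. By Lemma \ref{l:reg}, $\zeta$ exists and is bounded in $H^5$ when $\xi$ is bounded in $H^4$. Coercivity shows that $\zeta$ depends continuously on $(t,\xi)$ in $H^2$. Hence $T$ is continuous and compact with values in $H^4$.

By Lemmas \ref{l:reg} and \ref{l:weak}, a fixed point of $T_t$ is a viscous wave for the pressure $t\varphi$. By Theorem \ref{t:apriori}, \eqref{total} and Lemma \ref{l:reg}, it satisfies
\begin{equation}\label{fixb}
[\xi]_\nu\le K_0t\ep<a_0,\qquad \norm{\xi}_{H^j(\Omega)}\le C_j\quad\text{for all }j,
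\end{equation}
where $C_j$ depends on $\nu$ and $\varphi$ but not on $t$ or $L$. So no fixed point lies on the boundary of the bounded open set
\[
\mathcal U=\{\xi\in H^4(\Omega)\cap\cV:\ [\xi]_\nu<a_0,\ \norm{\xi}_{H^4}<C_4+1\}.
\]
For $t=0$ the only fixed point is $0$. Its index is $1$, because $\norm{T_0(\xi)}_{H^4}=O(\norm{\xi}_{H^4}^2)$. By the excision and homotopy properties of the Leray-Schauder degree \cite{De}, $T_1$ has a fixed point in $\mathcal U$.

For $\Sigma=\R$, let $L\to\infty$. By \eqref{fixb}, a subsequence of the periodic waves converges locally, with all derivatives, to some $\xi\in H^\infty(\R\times(0,1))\cap\cV$ with $[\xi]_\nu\le a_0$. The limit satisfies \eqref{weak}, so it is a viscous wave.
\end{proof}

\section{The inviscid limit}\label{s:limit}

From now on $\Sigma=\R$.

\subsection{Small irrotational waves}

\begin{prop}\label{p:euler}
There is $a_1>0$ such that the following hold for irrotational waves with $\norm{D\xi}_\infty\le a_1$.
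\begin{enumerate}
\item Such a wave satisfies the radiation condition if and only if $\cE\le0$ on $(-\infty,-r)$. In that case $\cE=0$ on $(-\infty,-r)$ and $\cE=\cR:=-\int\varphi\eta'\,dx$ on $(r,\infty)$.
\item For each $\varphi$, at most one such wave satisfies the radiation condition.
\item If it does and $g<1$, then $\cR=0$. If it does, $g>1$, and $\norm{D\xi}_\infty\le K\ep$, then \eqref{drag} holds.
\end{enumerate}
\end{prop}

\begin{proof}
For an irrotational wave we have $\cE'=-\varphi\eta'$ and $\cE=\cE_2[\xi]+O(\int_0^1|D\xi|^3\,dz)$. In particular,
\begin{equation}\label{Equad}
|\cE(x)|\lesssim\int_0^1|D\xi(x,z)|^2\,dz .
\end{equation}
So the radiation condition implies the stated values of $\cE$.

Conversely, suppose that $\cE\le0$ on $(-\infty,-r)$, or that $g<1$. Let $N(x)=\sup_{x'\le x-1}\norm{D\xi}_{L^2(Q_{x'})}$. We claim that, for small $a_1$, there is $R=R(g)$ such that
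\begin{equation}\label{halve}
N(x-R)\le\tfrac12N(x)\qquad\text{for }x\le-r .
\end{equation}
If not, there are such waves $\xi_n$ with $\norm{D\xi_n}_\infty\le1/n$, and points $x_n\le-r$ and $x_n'\le x_n-n-1$, for which $\norm{D\xi_n}_{L^2(Q_{x_n'})}>\frac12N_n(x_n)$. The functions $\zeta_n=\xi_n(x_n'+\cdot,\cdot)/N_n(x_n)$ solve \eqref{linE} in $\{x<n\}$ with $\varphi=0$ and $|f_n|\le C|D\zeta_n|/n$.

A subsequence converges weakly in $H^1_\loc$ to a solution $\zeta$ with zero data and $|D\zeta|_0\le1$. The functions and their traces converge strongly in $L^2_\loc$. Testing the difference of the equations with $\chi(x)^2(\zeta_n-\zeta)$ shows that the gradients also converge strongly in $L^2_\loc$. Hence $\zeta\neq0$, and $\cE_2[\zeta]\le0$ when $g>1$. This contradicts Lemma \ref{l:liou} and proves \eqref{halve}.

Thus $D\xi$ decays exponentially upstream, which completes the first item. If $g<1$, we can apply \eqref{halve} to $\xi(-x,z)$ as well. Then $D\xi$ also decays downstream, and $\cR=0$ by \eqref{Equad}.

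Fix $0<\lambda<\min\{\lambda_+,R^{-1}\log2\}$. Every wave under consideration that satisfies the radiation condition has $e^{-\lambda x}D\xi\in L^2$. The difference $\zeta$ of two of them solves \eqref{linE} with $\varphi=0$ and $|f|\le Ca_1|D\zeta|$. After decreasing $a_1$, Lemma \ref{l:wt} gives $\zeta=0$.

The same lemma gives $\norm{e^{-\lambda x}D\xi}_{L^2}\lesssim\ep$. Let $\xi_1$ be the solution that it provides for $f=0$. If $\norm{D\xi}_\infty\le K\ep$, then $\xi-\xi_1$ solves \eqref{linE} with $\varphi=0$ and $|f|\lesssim\ep|D\xi|$. Therefore $\norm{e^{-\lambda x}D(\xi-\xi_1)}_{L^2}\lesssim\ep^2$. Since $\cR=\int\varphi'\eta\,dx$, the last assertion of Lemma \ref{l:wt} yields \eqref{drag}.
\end{proof}

\subsection{Local limits of viscous waves}

Fix $\varphi$ with $\ep\le\ep_0$, where $\ep_0$ is small and $K\ep_0\le a_1$. By Theorem \ref{T1}, the estimates of Section \ref{s:nonlin} hold with $\delta\lesssim\ep$. Since $\cE(\pm\infty)=0$, the identity \eqref{dflux} gives
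\begin{equation}\label{signs}
\cE(x)=-\fD((-\infty,x))\le0\quad\text{for }x\le-r,\qquad \cE(x)=\fD((x,\infty))\ge0\quad\text{for }x\ge r .
\end{equation}

\begin{lem}\label{l:cacc}
For $\theta\in C_c^\infty((0,1))$ and $x_0\in\R$ we have $\int_{Q_{x_0}}\omega^2\theta^2\le C_\theta\,\fD((-\infty,x_0+2))\le C_\theta\ep^2$.
\end{lem}

\begin{proof}
Let $\chi(x)$ be smooth and nonincreasing, equal to $1$ for $x\le x_0-1$ and to $0$ for $x\ge x_0+2$, with $-(\chi^2)'\ge c$ on $[x_0,x_0+1]$. Multiply $\cL\omega=0$ by $J\omega\chi^2\theta^2$ and integrate. Since $Jv\cdot\nabla=\p_x$, we get
\[
-\frac12\int(\chi^2)'\theta^2\omega^2+\nu\int J|\nabla(\chi\theta\omega)|^2=\nu\int J\omega^2|\nabla(\chi\theta)|^2 .
\]
Now use \eqref{kornD} and \eqref{total}.
\end{proof}

Let $\nu_n\to0$, and write $\xi_n=\xi^{\nu_n}$. After passing to a subsequence, $B_n(0,\cdot)$ converges weakly-$*$ in $L^\infty(0,1)$ to some function $B_0$.

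\begin{lem}\label{l:loc}
Suppose that either $x_n=0$ for all $n$, or $|x_n|\to\infty$ and $\nu_nx_n\to0$. Put $\varphi_*=\varphi$ in the first case and $\varphi_*=0$ in the second. Along a subsequence, the translates $\xi_n(x_n+\cdot,\cdot)$ converge to a function $\xi$ in the following sense.
\begin{enumerate}
\item Their $x$-derivatives of order at most $3$ converge locally uniformly, and their gradients converge in $L^q_\loc(\overline\Omega)$ for every $q<\infty$.
\item The translates of $p_n$ and $\Pi_n$ converge locally uniformly to a function $\Pi$.
\item The translates of $\cE_n$ converge in $L^1_\loc$ to the flux \eqref{flux} of $\xi$, computed with $\nu=0$ and $p=\Pi$.
\end{enumerate}
The limit satisfies $\norm{D\xi}_\infty\le K\ep$, $|D\xi|_4+|\Pi_z|_3<\infty$, and
\begin{equation}\label{limeq}
\Pi=B_0(z)+\sA_2(D\xi),\qquad \p_x\sA_1(D\xi)+\Pi_z=0,\qquad \Pi(\cdot,1)=g\eta+\varphi_* .
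\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{l:cacc}, \eqref{vort} and Proposition \ref{p:tang}, the translates are bounded in $H^2$ on compact subsets of the open strip. Their gradients are also uniformly bounded. Together with Corollary \ref{c:pt}, this gives the convergence and the bounds. The last two equations in \eqref{limeq} are the limit of \eqref{Pi}.

By \eqref{slow} and Lemma \ref{l:cacc}, for every $\theta\in C_c^\infty((0,1))$,
\[
\Big|\int_0^1\big(B_n(x,z)-B_n(0,z)\big)\theta(z)\,dz\Big|\le C_\theta\big(\sqrt{\nu_n}+\nu_n|x|\big).
\]
Since $\nu_nx_n\to0$, the translates of $B_n=p_n-\sA_2(D\xi_n)$ converge weakly to $B_0$. This is the first equation.
\end{proof}

\subsection{Absence of upstream influence}

\begin{prop}\label{p:noup}
We have $B_0=0$. Moreover, if $\sqrt{\nu_n}\,\ell_n\to\infty$ and $\nu_n\ell_n\to0$, then $\fD_n((\ell_n,\infty))\to0$ along a subsequence.
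\end{prop}

\begin{proof}
Let $\ell_n$ be as in the statement, for instance $\ell_n=\nu_n^{-3/4}$, and put $R_n=(\sqrt{\nu_n}\,\ell_n)^{1/2}\to\infty$. By \eqref{total}, $\norm{D^2\xi_n}_{L^2}^2\lesssim1/\nu_n$. By the pigeonhole principle there are points $x_n^\pm$ with $\pm x_n^\pm\in[\ell_n/2,\ell_n]$ such that
\begin{equation}\label{good}
\sqrt{\nu_n}\int_{|x-x_n^\pm|<R_n}\int_0^1|D^2\xi_n|^2\,dz\,dx\lesssim\frac{R_n}{\sqrt{\nu_n}\,\ell_n}\to0 .
\end{equation}
Let $(\xi^\pm,\Pi^\pm)$ be the limits that Lemma \ref{l:loc} gives at these points, along a common subsequence. In the first two steps we fix one sign, drop it from the notation, and translate $x_n^\pm$ to the origin.

\emph{Step 1: the limit pressure is constant along the bottom.} Fix $\theta\in C_c^\infty((0,1))$ with integral $1$. Set $\theta_n(z)=\nu_n^{-1/2}\theta(z/\sqrt{\nu_n})$ and
\[
\beta_n(x)=\int_0^1\big(B_n-\nu_n\omega_n\p_x\xi_n\big)\theta_n\,dz .
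\]
Let $I$ be a bounded interval. By \eqref{slow} and \eqref{good},
\[
\int_I|\beta_n'|\,dx\le C_I\Big(\nu_n^{1/4}\norm{\omega_n}_{L^2(I\times(0,1))}+\sqrt{\nu_n}\,\norm{\omega_n}^2_{L^2(I\times(0,1))}\Big)\to0 .
\]
The no-slip condition gives $|q_n(x,z)|\lesssim|D\xi_n(x,z)|\le\sqrt z\,\norm{D^2\xi_n(x,\cdot)}_{L^2}$. So $\int q_n\theta_n\,dz\to0$ in $L^2(I)$, again by \eqref{good}. Also $\nu_n\omega_n\to0$ uniformly, and $\int p_n\theta_n\,dz\to\Pi(\cdot,0)$ uniformly on $I$. Hence $\beta_n\to\Pi(\cdot,0)$ in $L^2(I)$, and $\Pi(\cdot,0)$ is constant.

\emph{Step 2: the limit is a parallel flow.} The function $\zeta=\xi_x$ belongs to $H^1_\loc(\overline\Omega)$ and vanishes at $z=0$. Differentiating \eqref{limeq} in $x$ shows that the vector field
\[
\sA'(D\xi)D\zeta=\big(\p_x\sA_1(D\xi),\,\Pi_x\big)
\]
is divergence free. Its normal trace on $z=0$ vanishes by Step 1. Extend $\zeta$ by zero, and the matrix $\sA'(D\xi)$ by the identity, to $-1<z<0$. We obtain a weak solution of a uniformly elliptic equation in $\R\times(-1,1)$ that vanishes on an open set. By Theorem \ref{t:ucp}, $\zeta=0$. Thus $\xi=\xi(z)$, and \eqref{limeq} reduces to
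\begin{equation}\label{shear}
\Pi=g\eta,\qquad \sA_2(0,\xi_z)=g\eta-B_0(z).
\end{equation}

\emph{Step 3: the two parallel flows coincide.} Subtracting the two versions of \eqref{shear} gives $\xi_z^+-\xi_z^-=(1+O(\ep))\,g\,(\eta^+-\eta^-)$. Integrating in $z$ gives $\eta^+-\eta^-=(1+O(\ep))\,g\,(\eta^+-\eta^-)$. Since $g\ne1$ and $\ep$ is small, $\eta^+=\eta^-$, and then $\xi^+=\xi^-$.

\emph{Step 4: they are trivial.} The two limits have the same constant flux. By \eqref{signs} it is both nonpositive and nonnegative, so it is zero. The functions $\cE_n$ are monotone on $\pm x\ge r$, so their translates converge to zero locally uniformly. By \eqref{signs},
\[
\fD_n((-\infty,x_n^-+2))+\fD_n((x_n^+,\infty))\to0 .
\]
This proves the second assertion. Lemma \ref{l:cacc}, with $x_0=x_n^-$, now shows that $\omega_n\to0$ in the interior of $Q_{x_n^-}$. By \eqref{vort}, $\sA_2(0,\xi_z^-)$ is constant, so $\xi^-=cz$ with $|c|\le K\ep$. The flux of this flow, with $p=gc$, is
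\[
\frac g2c^2+\frac{c^2}{2(1+c)^2}-gc^2=\frac{c^2}{2}\Big(\frac1{(1+c)^2}-g\Big).
\]
It vanishes, and $g\neq1$, so $c=0$. Then \eqref{shear} gives $B_0=0$.
\end{proof}

\subsection{Convergence and dissipation}\label{s:final}

\begin{proof}[Proof of Theorem \ref{T2}]
Take any sequence $\nu_n\to0$, and apply Lemma \ref{l:loc} with $x_n=0$. By Proposition \ref{p:noup}, the limit $\xi$ is a weak solution of \eqref{Eflat} with $\Pi=\sA_2(D\xi)$. The functions $\Pi$ and $\xi_x$ are H\"older continuous up to the boundary, and $\xi_z$ is a smooth function of them. Hence $\xi\in C^{1,1/2}_\loc(\overline\Omega)$. The problem \eqref{Eflat} is uniformly elliptic with an oblique boundary condition, so difference quotients in $x$ and Schauder estimates show that $\xi$ is smooth.

Thus $\xi$ is an irrotational wave with $\norm{D\xi}_\infty\le K\ep\le a_1$. By \eqref{signs}, its flux is nonpositive on $(-\infty,-r)$. By Proposition \ref{p:euler}, it satisfies the radiation condition and is the only such wave. Viscous waves exist by Theorem \ref{T1}, so this proves the first item. The limit does not depend on the sequence, so the whole family converges in the sense of Lemma \ref{l:loc}. This proves the second item.
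\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The first item follows from \eqref{total} and the convergence of $\eta^\nu$. The second is part of Proposition \ref{p:euler}. That proposition and \eqref{Equad} also give the lower bound on $D\xi^0$ stated after the theorem.

For the third item, Proposition \ref{p:noup} applies along every sequence $\nu_n\to0$ with $\ell_n=\min\{\ell_{\nu_n}^+,\nu_n^{-3/4}\}$. Hence $\fD^\nu((\ell_\nu^+,\infty))\to0$. Next, the monotone functions $\cE^\nu$ converge to $\cR$ in $L^1_\loc((r,\infty))$, and hence pointwise. By \eqref{signs},
\begin{equation}\label{nearD}
\fD^\nu((-\infty,r+1))=\fD^\nu(\R)-\cE^\nu(r+1)\to0 .
\end{equation}
It remains to estimate the dissipation between the source and $\ell_\nu^-$. We may assume that $\ell_\nu^-\ge r+1$, and we drop the superscript $\nu$.

Let $\theta$ be smooth, with $\theta(0)=1$ and $\theta=0$ on $[1,\infty)$. Put $h=p(x,0)\,\theta(z/\sqrt\nu)$ and $Y=B-h$, so that $Y=0$ at $z=0$ and $|Y|\lesssim\ep$. By Corollary \ref{c:pt},
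\[
\int_0^1(|h|+|h_x|)\,dz\lesssim\sqrt\nu,\qquad \int_0^1|\nabla h|\,dz\lesssim1,\qquad \nu|\omega|\lesssim\sqrt\nu,\qquad \nu|\omega_x|\lesssim1 .
\]
Insert $Y$ in \eqref{BY} and use \eqref{Bz} to evaluate $\nabla z\cdot\nabla B$. These bounds give
\[
\frac{d}{dx}\int_0^1\Big(\frac12Y^2-\nu\xi_x\omega Y\Big)dz+\nu\int_0^1J\big(|v|^2+Y\big)\omega^2\,dz=O(\sqrt\nu).
\]
By Theorem \ref{T2}, $B\to0$ in $L^2(Q_0)$. So we can choose $x_\nu\in(0,1)$ with $\norm{B(x_\nu,\cdot)}_{L^2}\to0$. Integrating from $x_\nu$ to $\ell_\nu^-$ yields
\[
\nu\int_{x_\nu}^{\ell_\nu^-}\int_0^1\omega^2\,dz\,dx\lesssim\norm{B(x_\nu,\cdot)}_{L^2}^2+\sqrt\nu\,\ell_\nu^-\to0 .
\]
By \eqref{vort} and Proposition \ref{p:tang}, $\fD((x_\nu,\ell_\nu^-))$ is at most a constant times this quantity plus $C\nu\ell_\nu^-$. Together with \eqref{nearD}, this completes the proof.
\end{proof}

\appendix
\section{Analysis tools}

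\subsection{Inequalities}

Korn's inequality \cite{DL}, applied to the field $(-\zeta_z,\zeta_x)$, shows that if $\zeta\in H^2(Q_x)$ and $\zeta=\zeta_z=0$ at $z=0$, then
\begin{equation}\label{korn}
\norm{\zeta}_{H^2(Q_x)}^2\le C\int_{Q_x}\big(4|\zeta_{xz}|^2+|\zeta_{zz}-\zeta_{xx}|^2\big).
\end{equation}
For $s\ge0$ and smooth $\Phi$ with $\Phi(0)=0$, we use the tame estimates \cite[Section 2.8]{BCD}
\begin{equation}\label{moser}
\norm{fh}_{H^s}\le C\big(\norm{f}_\infty\norm{h}_{H^s}+\norm{h}_\infty\norm{f}_{H^s}\big),\qquad \norm{\Phi(f)}_{H^s}\le C(\norm{f}_\infty)\norm{f}_{H^s}.
\end{equation}
The one-dimensional Sobolev inequality, applied in each variable, gives
\begin{equation}\label{embed}
\norm{f}_{C^{1/2}_b}\le C\big(|f|_1+|f_z|_1\big),\qquad \norm{f}_\infty^2\le C|f|_1\big(|f|_1+|f_z|_1\big).
\end{equation}

\subsection{Regularity at fixed viscosity}

\begin{lem}\label{l:reg}
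Let $\Sigma=L\T$ with $L\ge1$, and let $\xi\in H^4(\Omega)\cap\cV$ with $[\xi]_\nu$ small. Then \eqref{frozen} has a unique solution $\zeta\in\cV$. It lies in $H^5$, with norm bounded in terms of $\nu$, $L$, $\varphi$ and $\norm{\xi}_{H^4}$. If $\zeta=\xi$, then $\xi\in H^\infty$ and $\norm{\xi}_{H^j}\le C(j,\nu)(\norm{\xi}_{H^2}+\norm{\varphi}_{H^j})$ for every $j\ge2$, uniformly in $L$.
\end{lem}

\begin{proof}
The first and last terms of $\mathfrak b(\zeta,\zeta)$ are integrals of $x$-derivatives and vanish. By \eqref{korn} and $\mathsf G(0)=0$, the left side of \eqref{frozen} is therefore coercive on $\cV$, with constant $c\nu$. The Lax-Milgram lemma gives $\zeta$.

We now use the $L^2$ regularity theory for coercive forms \cite{Ag}, in which one takes difference quotients in $x$ and recovers the remaining $z$-derivatives from the equation. For $j\ge1$ it gives
\[
\norm{\zeta}_{H^{j+2}}\le C(j,\nu)\Big(\norm{\zeta}_{H^{j+1}}+\norm{F}_{H^{j-1}}+\norm{\varphi}_{H^j}+\sum_{|\beta|\le j}\norm{[D^\beta,\mathsf G(D\xi)]D^2\zeta}_{L^2}\Big).
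\]
For $\xi\in H^4$ we have $F\in H^2$ and $\mathsf G(D\xi)\in H^3$. For $j\le3$, Sobolev embedding then bounds the commutators by $C(\norm{\xi}_{H^4})\norm{\zeta}_{H^{j+1}}$, and so $\zeta\in H^5$. If $\zeta=\xi$, we use $\norm{D^2\xi}_\infty\le\nu^{-1/2}$, the estimates \eqref{moser}, and the Moser commutator inequality
\[
\norm{[D^\beta,f]h}_{L^2}\le C\big(\norm{Df}_\infty\norm{h}_{H^{j-1}}+\norm{h}_\infty\norm{Df}_{H^{j-1}}\big).
\]
These bound $\norm{F}_{H^{j-1}}$ and the commutators by $C(j,\nu)\norm{\xi}_{H^{j+1}}$. Induction on $j$ finishes the proof.
\end{proof}

\subsection{Unique continuation}

The following is a special case of the main theorem of \cite{Al}.

\begin{thm}\label{t:ucp}
Let $U\subseteq\R^2$ be open and connected, and let $M$ be a bounded, measurable, uniformly positive definite matrix field on $U$. If $\zeta\in H^1_\loc(U)$ is a weak solution of $D\cdot(MD\zeta)=0$ that vanishes on a nonempty open set, then $\zeta=0$.
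\end{thm}

\end{document}
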